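# Optimal Heating Times in Short- and Long-range Interacting Floquet Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how the shortest possible heating time $\tau^*$ of a periodically driven spin system scales with the frequency $\omega$, without assuming a weak drive. In nearest-neighbor chains with bandwidth at most $W$ per site, heating is factorially slow: $\ln\tau^*=(\omega/W)[\ln\omega+O(\ln\ln\omega)]$. For couplings $e^{-ar^\gamma}$, $\ln\tau^*$ is of order $\omega(\ln\omega)^{1-1/\gamma}$ if $\gamma>1$, and of order $\omega\ln^*\omega$ if $\gamma=1$, where $\ln^*$ is the iterated logarithm. It is of order $\omega$ for $\gamma<1$, for every summable power law, and in two or more dimensions. In each case a bound valid for all Hamiltonians and states is matched by a spin-1/2 model that absorbs a finite energy density on that time scale. We also bound the error made by evolving with a static Hamiltonian $D_{\rm eff}$.

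---

A fast periodic drive can give a many-body system an effective Hamiltonian that no static control provides. The drive also supplies energy, so the engineered dynamics lasts only until the system heats.

Machado, Meyer, Else, Nayak and Yao [1] simulated short-range and power-law spin chains and fitted both to $\tau^*\sim e^{\omega/J_{\rm eff}}$. The bound $\tau^*\ge e^{c\omega}$ is a theorem for few-body interactions of bounded local strength, including summable power laws [2,3]. Later work developed the long-range theory further [4,5].

Operator growth suggests that one dimension is special. In finite-range chains, matrix elements and linear-response spectra decay faster than exponentially [6–9]. In particular, Avdoshkin and Dymarsky bound matrix elements by $e^{-(\omega/2J)\ln\omega+O(\omega)}$ for bonds of norm $J$ [9]. Bouch [10] and Cao [11] proved lower bounds on operator growth. Recent work shows that complex-time evolution is entire for exponentially decaying couplings [12], while stretched-exponential tails can change a chain's thermodynamics [13]. These results concern static Hamiltonians or infinitesimal drives. To our knowledge, no superexponential heating time has been proved for general chains at finite drive strength, and the exponential bound has not been shown to be attained.

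Here we settle both questions. We prove superexponential bounds for rapidly decaying couplings in one dimension, with the exact leading constant for nearest-neighbor chains. We then construct models that match these bounds, and that match the exponential bound in the remaining cases.

*Model and Probes*—Consider $L$ finite-dimensional spins filling a box in $\mathbb Z^d$, with a piecewise continuous Hamiltonian of period $T=2\pi/\omega$:

$$H(t)=\sum_x h_x(t)+\sum_{x<y}h_{xy}(t),\qquad \|h_x\|\le1,\quad\|h_{xy}\|\le f(|x-y|).\tag{1}$$

We assume $0\le f\le1$ and $\kappa=1+\sum_{x\ne0}f(|x|)<\infty$, and call this class $\mathcal C(d,f)$. The evolution over one period is $U$. The time average of $H(t)$ is $\bar H$, denoted $D^{(0)}_{\rm eff}$ in Ref. [1].

To identify constants we use a second class, $\mathcal N(W,K)$, with $0<W\le2$ and $K\ge0$. It consists of nearest-neighbor chains $H(t)=\sum_bh_b(t)$ with $\|h_b(t)\|\le1$. For every interval $I$ of bonds, the spectrum of $\sum_{b\in I}\bar h_b$ must have width at most $W|I|+K$. Every bounded finite-range chain takes this form after grouping sites and choosing units.

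Our probe is the energy density. Given a class and $\eta>0$, let $\tau^*(\omega)$ be the first time $t\in T\mathbb N$ at which some member of the class, in some initial state, has

$$|\langle\bar H\rangle_t-\langle\bar H\rangle_0|\ge\eta L.$$

A lower bound on $\tau^*$ thus applies to every system size, drive and state. Positive constants $c,C$ depend only on the class and on $\eta$. Throughout, $\omega$ is sufficiently large.

*Optimal thermalization times*—Let $\ln^*x$ be the number of logarithms needed to bring $x$ down to at most 1.

**Theorem 1.** *For $0<\eta\le1/12$, the class $\mathcal C(d,f)$ satisfies*

$$c\,\omega F(\omega)\le\ln\tau^*\le C\,\omega F(\omega),$$

*with $F$ given below, where $a>0$ and $R_0\ge1$.*

| $d$ | $f(r)$ | $F(\omega)$ |
|---|---|---|
| 1 | $1$ for $r\le R_0$, otherwise $0$ | $\ln\omega$ |
| 1 | $e^{-ar^\gamma}$, $\gamma>1$ | $(\ln\omega)^{1-1/\gamma}$ |
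| 1 | $e^{-ar}$ | $\ln^*\omega$ |
| 1 | $e^{-ar^\gamma}$, $0<\gamma<1$; or $r^{-\alpha}$, $\alpha>1$ | $1$ |
| $\ge2$ | summable, with $f(1)>0$ | $1$ |

**Theorem 2.** *For $0<\eta\le W/2$, the class $\mathcal N(W,K)$ satisfies*

$$\frac\omega W(\ln\omega-8\ln\ln\omega)\le\ln\tau^*\le\frac\omega W(\ln\omega+2\ln\ln\omega).$$

The lower bounds hold for every $\eta>0$. Those in the last two rows of the table are the known bounds of Ref. [2]. All upper bounds are realized by two-body spin-1/2 systems of arbitrarily large size, started in a product state.

Theorem 2 applies to the short-range model of Ref. [1] once its spins are grouped in pairs. The spectral width of a translation-invariant chain is additive up to a bounded error when segments are joined. We may therefore take $W=2w$, where $w$ is the bandwidth of $\bar H$ per spin. The heating time of that model is at least $\exp[(1-o(1))\,\omega\ln\omega/2w]$. Hence no constant $J_{\rm eff}$ describes it at high frequency. The drive amplitude does not enter the leading term of this bound.

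One optimization problem underlies Theorem 1. Let $\mathcal T$ be a rooted tree whose vertices are distinct lattice sites. Write $s_v$ for the number of descendants of $v$, including $v$, and $|e|$ for the length of an edge. With $\phi=-\ln f$, define the cost

$$S(\mathcal T)=\sum_v\ln s_v+\sum_e\phi(|e|).\tag{2}$$

A tree with $n$ vertices can be grown from its root in $n!/\prod_vs_v$ orders [14]. So $e^{-S}$ is the product of the couplings times the fraction of orders that are allowed. Absorbing one quantum takes $n\sim\omega$ spins, and the cheapest tree of that size sets $\ln\tau^*$. The use of growth orders to study operator spreading goes back to Bouch [10].

*Prethermal effective Hamiltonian*—The lower bounds follow from an estimate over one period, proved in Secs. S2 and S3.

**Proposition 3.** *Each Hamiltonian in these classes has a Hermitian $D_{\rm eff}=\sum_XD_X$, with $D_X$ supported on the set of sites $X$, such that*

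$$\|D_{\rm eff}-\bar H\|\le CL/\omega,\qquad\sum_X|X|\,\|D_X\|\le CL.\tag{3}$$

*With $G=e^{-iTD_{\rm eff}}$, every single-site operator $O$ obeys*

$$\|UOU^\dagger-GOG^\dagger\|\le\varepsilon\|O\|.\tag{4}$$

*Here $\ln(1/\varepsilon)=c\,\omega F(\omega)$ for $\mathcal C(d,f)$, and $\ln(1/\varepsilon)=(\omega/W)(\ln\omega-7\ln\ln\omega-C)$ for $\mathcal N(W,K)$.*

To use this, put $V=G^\dagger U$, so that (4) reads $\|[V,O]\|\le\varepsilon\|O\|$. Averaging $V$ over unitary conjugations on one site changes it by at most $\varepsilon$. Averaging over all sites of $X$ changes it by at most $|X|\varepsilon$, and the result commutes with every operator $O_X$ on $X$. Hence

$$\|[V,O_X]\|\le2|X|\varepsilon\|O_X\|.\tag{5}$$

By (3), $\|UD_{\rm eff}U^\dagger-D_{\rm eff}\|=\|[V,D_{\rm eff}]\|\le C\varepsilon L$. It follows that

$$|\langle\bar H\rangle_t-\langle\bar H\rangle_0|/L\le C/\omega+C\varepsilon t/T.$$

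Thus $\tau^*\ge cT/\varepsilon$, which proves the lower bounds in Theorems 1 and 2.

The same $D_{\rm eff}$ generates the local dynamics. For single-site $O$ with $\|O\|\le1$ and $t=kT$, define

$$O(t)=U^{-k}OU^k,\qquad \delta O(t)=O(t)-G^{-k}OG^k.$$

Let $\|B\|_F^2=\mathrm{Tr}(B^\dagger B)/\mathrm{Tr}\,1$.

**Corollary 4.** *(a) For $\mathcal N(W,K)$ and the first three rows of the table, $\|\delta O(t)\|\le C\varepsilon\,\omega t(1+t)$.*

*(b) For spin-1/2 chains with $f=r^{-\alpha}$ and any $\alpha>1$, $\|\delta O(t)\|_F\le Ce^{-c\omega}t(1+t)$.*

*Proof.* In either norm, telescoping gives $\|\delta O(kT)\|\le\sum_{j=1}^k\|[V,O(jT)]\|$.

For (a), use the Lieb–Robinson bound [15]. It approximates $O(t)$ to within $Ce^{-cr}$ by an operator supported within distance $Ct+r$ of the original site. Applying (5) to the first approximant and to successive differences gives $\|[V,O(t)]\|\le C\varepsilon(1+t)$.

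For (b), we may assume $\alpha<2$ and remove on-site terms by a sitewise interaction picture. Chen and Lucas [16, Theorem 4.1] treat time-dependent two-body couplings with $1<\alpha<2$. They show that the Pauli strings of $O(t)$ reaching distance $R$ on a given side have total Frobenius norm at most $C(t/R^{\alpha-1})^{1/2}$. Deleting these strings on both sides is a normalized partial trace, so it does not increase the operator norm. Then (5) gives

$$\|[V,O(t)]\|_F\le CR\varepsilon+C(t/R^{\alpha-1})^{1/2}.$$

Take $R\approx\varepsilon^{-1/2}$. ∎

Part (b) covers the range $1<\alpha<2$ singled out in Ref. [1]. It bounds the root-mean-square error over all $\hat z$ product states for exponentially long times. It gives no bound for a particular low-temperature state.

*Conclusion*—The fastest possible heating depends on the tail of the interaction. Finite-range chains are protected for factorially long times. Any power-law tail, however steep, permits heating in exponential time. Exponential decay lies at the boundary between these behaviors.

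Our upper bounds establish optimality for each class. The models attaining them depend on $\omega$, are tuned to resonance, and absorb energy coherently. We do not prove that a fixed generic Hamiltonian heats this quickly. The results are also asymptotic, so they do not conflict with exponential fits over the frequency window of Ref. [1].

---

# Supplementary Information

## S1. The cost of a tree

**Lemma 5.** *In the first three rows of the table, every tree with $n$ vertices has $S\ge cnF(n)$ for large $n$. In every row, there are trees of degree at most 4 with $N$ vertices and $S\le CNF(N)$. These fill an interval of any large length $N$ if $d=1$, and a square with $N=4^k$ sites if $d\ge2$.*

### Lower bounds

A cheap tree on the line must spend length on many separate scales.

**Claim.** *Suppose $\sum_v\ln s_v\le An$ and $\sum_e|e|\le An$, with $A\ge1$. Let $r\ge1$ and $R=40A^2e^{8Ar}\le n$. Then the edges with $r<|e|\le R$ have total length at least $n/8$.*

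*Proof.* Set $k=e^{8Ar}$ and call $\{v:s_v\ge k\}$ the trunk. It is a subtree containing the root, with at most $An/\ln k=n/(8r)$ vertices. Its edges of length at most $r$ therefore have total length at most $n/8$.

The other vertices form branches hanging from the trunk, each of size less than $k$. Define the length of a branch as the total length of its edges, including the one joining it to the trunk. Branches whose length exceeds $2A$ times their size contain at most $n/2$ vertices. So at least $n/2$ vertices lie within distance $2Ak$ of the trunk.

Delete the trunk edges longer than $R$. This leaves at most $An/R+1\le2An/R$ components. A component of total edge length $\ell$ lies in an interval of length $\ell$, so at most $\ell+5Ak$ sites are within $2Ak$ of it. The remaining trunk edges thus have total length at least

$$n/2-10A^2kn/R=n/4.$$

Subtracting the edges of length at most $r$ proves the claim. ∎

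For finite range, a tree of finite cost has no edge longer than $R_0$. Take $A=\max(R_0,S/n)$ and $r=R_0$. The claim forces $40A^2e^{8AR_0}>n$, so $A\ge c\ln n$.

For $f=e^{-ar^\gamma}$ with $\gamma\ge1$, take $A=\max\{1,S/(n\min(1,a))\}$. Both hypotheses hold, and $\sum_e|e|^\gamma\le An$.

If $\gamma>1$, we may assume $A\le(\ln n)/16$. Choose $r=(\ln n)/(16A)$, so that $R=40A^2\sqrt n\le n$. The claim gives $A\ge r^{\gamma-1}/8$, and hence $A\ge c(\ln n)^{1-1/\gamma}$.

If $\gamma=1$, set $r_0=A$ and $r_{j+1}=40A^2e^{8Ar_j}$. The windows $(r_j,r_{j+1}]$ are disjoint, and each with $r_{j+1}\le n$ carries length at least $n/8$. Hence $n<r_{\lfloor8A\rfloor+1}$. Since $r_{j+1}\le\exp\exp\exp r_j$, we obtain

$$\ln^*n\le\ln^*A+3(8A+1)\le CA.$$

### Constructions

For $d=1$, choose integer scales $1=\ell_0<\dots<\ell_q\le N$, each at least twice the previous one, and put $\ell_{q+1}=N$. Define a level-$j$ tree on an interval of at most $\ell_{j+1}$ sites recursively:

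1. Cut the interval into pieces of $\ell_j$ sites, the last possibly shorter.
2. Join the leftmost sites of the pieces in a path rooted at the left end. Call these sites level-$j$ vertices.
3. Put a level-$(j-1)$ tree on the rest of each piece, if nonempty. Attach it to the piece's leftmost site by a unit edge.

Use the level-$q$ tree on all $N$ sites. Every vertex has at most two children. There are at most $N/\ell_j$ path edges at level $j$. The number $p_j$ of level-$j$ vertices satisfies $p_j\le N/\ell_j+p_{j+1}$, with $p_{q+1}=1$, so $p_j\le3N/\ell_j$. Each of them has $s_v\le\ell_{j+1}$. Therefore

$$\frac SN\le\phi(1)+\sum_{j=0}^q\frac{\phi(\ell_j)+3\ln\ell_{j+1}}{\ell_j}.$$

The following choices give $S\le CNF(N)$.

- **Finite range:** take $q=0$.
- **$\gamma>1$:** take $\ell_j=2^j$, stopping at $\ell_q\approx(\ln N)^{1/\gamma}$. The sum is $O(\ell_q^{\gamma-1}+\ln N/\ell_q)$.
- **$\gamma=1$:** take $\ell_{j+1}=2^{\ell_j}$ for as long as this is at most $N$. There are $O(\ln^*N)$ bounded terms.
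- **$\gamma<1$ or a power law:** take $\ell_j=2^j$ up to $N$. The sum is bounded.

For $d\ge2$, trees of linear cost were first found by Bouch [10]. The following version fills a square. On $\{0,\dots,2^k-1\}^2$, let $\nu(x)$ be the exponent of 2 in $x$, with $\nu(0)=k$. The parent of $(x,y)\ne(0,0)$ is $(x,y-1)$ if $\nu(x)\ge\nu(y)$, and $(x-1,y)$ otherwise.

The level $\max(\nu(x),\nu(y))$ never decreases toward the root. The subtree of a level-$j$ vertex is therefore confined to one cell of the grid of spacing $2^{j+1}$, so $s_v\le4^{j+1}$. At most $2N/2^j$ vertices have level $j$. Summing over $j$ gives $S\le N[\phi(1)+8\ln4]$. ∎

## S2. Calculation of $D_{\rm eff}$ for $\mathcal C(d,f)$

We truncate the Magnus expansion as in Ref. [2]. Lemma 5 allows truncation at order $\omega F(\omega)$ rather than $\omega$.

### Nested commutators

Give a site weight 1 and a pair $\{x,y\}$ weight $f(|x-y|)$. Consider sequences $e_1,\dots,e_p$ of sites and pairs in which each $e_i$ meets $\{0\}\cup e_1\cup\dots\cup e_{i-1}$. Let $B_p$ be $2^p$ times the sum, over such sequences, of the product of their weights. For single-site $O$,

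$$\|\mathrm{ad}_{H(t_p)}\cdots\mathrm{ad}_{H(t_1)}O\|\le B_p\|O\|.$$

Each $e_i$ either lies inside the current support or adds one site. The steps that add sites define a tree with $n\le p+1$ vertices and an order of growth. Every other step has total weight at most $\kappa n$.

Let $Z_n=\sum e^{-S(\mathcal T)}$, summed over $n$-vertex trees rooted at 0. Using $n!\le n^{n-1}$,

$$B_p\le2^p\sum_{n=1}^{p+1}\binom p{n-1}(\kappa n)^{p-n+1}n!\,Z_n\le(4\kappa)^p\max_{n\le p+1}n^pZ_n.$$

There are at most $4^{n-1}$ rooted plane trees with $n$ vertices. Summing freely over edge displacements gives $Z_n\le(4\kappa)^{n-1}$. Hence $B_p\le(Cp)^p$ in every row.

In the first three rows $\sqrt f$ is also summable. Write $e^{-S}=e^{-S/2}e^{-S/2}$, and apply Lemma 5 to one factor and the preceding count to the other. This gives

$$B_p\le C_1^p\max_{n\le p+1}n^pe^{-cnF(n)}.$$

Set $n_0=1/(8TC_1)$. For $n>n_0$ we have $n^p\le n_0^pe^{pn/n_0}$. The maximum is therefore at most $n_0^p$ whenever $p\le cn_0F(n_0)$. In every row, then, there is an integer $m\ge c\,\omega F(\omega)$ with

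$$B_p\le(8T)^{-p}\qquad(1\le p\le2m).\tag{6}$$

### Truncation

Replace $H$ by $\lambda H$, and write $\ln U(\lambda)=\sum_j\lambda^j\Omega_j$ for small $\lambda$. Substituting the Dyson series into the logarithm gives

$$\Omega_j=(-i)^j\int_{[0,T]^j}c_j(\mathbf t)\,H(t_j)\cdots H(t_1)\,d\mathbf t,\qquad|c_j|\le2^{j-1},$$

since there is one term for each composition of $j$. The same formula gives $\mathrm{ad}_{\Omega_j}$ when each $H$ is replaced by $\mathrm{ad}_H$.

Because $\Omega_j$ is a Lie polynomial, the product may also be replaced by $j^{-1}[H(t_j),[\dots,H(t_1)]]$. This is the Dynkin–Specht–Wever theorem; see Ref. [17] for the Magnus expansion. Thus $\Omega_j$ is anti-Hermitian and is a sum of terms $\Omega_{j,X}$ with $|X|\le j+1$, satisfying

$$\sum_X|X|\,\|\Omega_{j,X}\|\le L(2T)^jB_j.$$

Define $\Omega=\sum_{j\le m}\Omega_j=-iTD_{\rm eff}$, noting that $\Omega_1=-iT\bar H$. Use $B_j\le(Cj)^j$ for $j\le T^{-1/2}$ and (6) for larger $j$. Then $\sum_{j=2}^m(2T)^jB_j\le CT^2$, which proves (3).

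To prove (4), expand $UOU^\dagger$ to order $m$. Conjugation preserves norms, so the integral remainder is at most $T^{m+1}B_{m+1}\|O\|\le8^{-m-1}\|O\|$.

Expand $GOG^\dagger=e^{\mathrm{ad}_\Omega}O$ by iterating

$$e^{s\,\mathrm{ad}_\Omega}B=B+\sum_{j\le m}\int_0^se^{s'\mathrm{ad}_\Omega}\,\mathrm{ad}_{\Omega_j}B\,ds'.$$

Stop expanding a term once its total degree $p$ in $H$ exceeds $m$. The terms of degree at most $m$ agree with those of $UOU^\dagger$, by the definition of the $\Omega_j$.

Each remainder has $m<p\le2m$ and norm at most $(2T)^pB_p\|O\|\le4^{-p}\|O\|$. There are at most $2^{p-1}$ remainders of degree $p$. Summing gives (4) with $\varepsilon=2^{-m}$. ∎

## S3. Calculation of $D_{\rm eff}$ for $\mathcal N(W,K)$

To obtain the exact constant, we truncate in spatial range and keep all orders in $T$. The range is chosen so that the bandwidth of a segment is just below $\omega$. This is a local counterpart of the convergence criterion for the Magnus series [17].

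### An algebra of interactions

An interaction is a family $\Phi=(\Phi_I)$ indexed by nonempty intervals of bonds, with $\Phi_I$ acting on the sites of $I$. Define

$$[\Phi,\Psi]_I=\sum_{I'\cup I''=I}[\Phi_{I'},\Psi_{I''}],\qquad\|\Phi\|_z=\sum_{\ell\ge1}z^{\ell-1}\max_{|I|=\ell}\|\Phi_I\|.$$

This is a Lie algebra, and $\Phi\mapsto\sum_I\Phi_I$ preserves brackets. The interactions with components only on lengths greater than $n$ form an ideal. Discarding such components gives a quotient Lie algebra $\mathfrak g_n$.

For $1\le z\le n$ and interactions of length at most $n$, the following bounds hold with or without discarding:

$$\|[\Phi,\Psi]\|_z\le8n\|\Phi\|_z\|\Psi\|_z,\tag{7}$$

$$\|[\bar H,\Phi]\|_z\le(Wn+K+4z)\|\Phi\|_z,\tag{8}$$

$$\|[H(t),H(s)]\|_z\le6z.\tag{9}$$

For (7), take intervals of lengths $j$ and $\ell$. Two relative positions make them adjacent, each with an extra weight $z$. There are $j+\ell-1$ overlapping positions, each with extra weight at most 1. The constant is therefore at most $2(2z+j+\ell-1)$. Setting $j=\ell=1$ gives (9).

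For (8), $[\bar H,\Phi]_I$ equals $[\sum_{b\in I}\bar h_b,\Phi_I]$ plus at most two terms that add an end bond. The first commutator is bounded by the spectral width times $\|\Phi_I\|$. The other two contribute $4z$.

Choose

$$\delta=1/\ln\omega,\qquad n=\lfloor(1-3\delta)\omega/W\rfloor,\qquad z=\delta^7\omega.$$

Then $nT\le C$, and (8) gives $T\|\mathrm{ad}_{\bar H}\|\le2\pi(1-2\delta)$ on $\mathfrak g_n$.

### An exact logarithm in $\mathfrak g_n$

For $0\le\lambda\le1$, let $\mathcal U_\lambda(t,s)$ be the propagator of $\dot\Phi=-i\lambda[H(t),\Phi]$ in $\mathfrak g_n$. It is an automorphism, and by (7) its norm is at most $e^{8nT}\le C$ over one period. Differentiating in $\lambda$ gives

$$\partial_\lambda\mathcal U_\lambda(T,0)=\mathrm{ad}_{A_\lambda}\,\mathcal U_\lambda(T,0),\qquad A_\lambda=-i\int_0^T\mathcal U_\lambda(T,t)H(t)\,dt.$$

We also have $\mathcal U_\lambda(T,t)H(t)-H(t)=-i\lambda\int_t^T\mathcal U_\lambda(T,s)[H(s),H(t)]\,ds$. So (9) gives

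$$\|A_\lambda+iT\bar H\|_z\le CzT^2.$$

Let $\beta(x)=x/(e^x-1)$, whose $k$th Taylor coefficient has modulus at most $4(2\pi)^{-k}$. Solve

$$\partial_\lambda\Omega=\beta(\mathrm{ad}_\Omega)A_\lambda,\qquad\Omega(0)=0,$$

among anti-Hermitian interactions. The solution continues while $\|\mathrm{ad}_\Omega\|$ stays below $2\pi$. By the formula for the derivative of an exponential, it satisfies $e^{\mathrm{ad}_{\Omega(\lambda)}}=\mathcal U_\lambda(T,0)$.

We show that it reaches $\lambda=1$. Write $\Omega=-i\lambda T\bar H+Y$ and $\beta_1(x)=(\beta(x)-1)/x$. Since $[\bar H,\bar H]=0$,

$$\partial_\lambda Y=\beta(\mathrm{ad}_\Omega)(A_\lambda+iT\bar H)-\beta_1(\mathrm{ad}_\Omega)[Y,iT\bar H].\tag{10}$$

As long as $8n\|Y\|_z\le2\pi\delta$, we have

$$\|\mathrm{ad}_\Omega\|\le2\pi(1-\rho_\lambda),\qquad\rho_\lambda=1-\delta-\lambda(1-2\delta)\ge\delta.$$

Then $\|\beta(\mathrm{ad}_\Omega)\|\le4/\rho_\lambda$ and $\|\beta_1(\mathrm{ad}_\Omega)\|\le4/(2\pi\rho_\lambda)$. Equation (10) yields

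$$\|\partial_\lambda Y\|_z\le\frac4{\rho_\lambda}\left(CzT^2+\|Y\|_z\right).$$

Since $\int_0^14\,d\lambda/\rho_\lambda\le5\ln(1/\delta)$, Grönwall's inequality gives

$$\|Y\|_z\le CzT^2\delta^{-5}\le CT\delta^2.$$

Hence $8n\|Y\|_z\le C\delta^2<2\pi\delta$. By continuity the assumed inequality never fails, and the solution reaches $\lambda=1$.

### Bounds on $D_{\rm eff}$

Put $\mathcal D=i\Omega(1)/T$ and $D_{\rm eff}=\sum_I\mathcal D_I$. Then $\|\mathcal D\|_z\le2$, which gives the second part of (3).

For the first part, the components of $Y$ of length at least 3 contribute at most $\|Y\|_z/z^2=O(T^2)$ per site. The components of length at most 2 solve (10) in $\mathfrak g_2$. In that algebra, with weight $z=1$, both $\mathrm{ad}_\Omega$ and $T\,\mathrm{ad}_{\bar H}$ are $O(T)$, and the source term is $O(T^2)$. These components are therefore also $O(T^2)$. Dividing by $T$ proves (3).

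For (4), regard $O$ as an interaction on one bond $b$, and evolve it in $\mathfrak g_n$ with $H(t)$. All its components contain $b$, and $\|\Phi(t)\|_z\le C\|O\|$.

The discarded part of $[H(t),\Phi(t)]$ lives on intervals that contain $b$ and have lengths in $(n,2n]$. There are at most $2n$ of each length. By (7), its sum has operator norm at most $Cn^2z^{-n}\|O\|$. Duhamel's formula gives

$$\Big\|UOU^\dagger-\sum_I\Phi_I(T)\Big\|\le Cn^2Tz^{-n}\|O\|.$$

The same argument with $\mathcal D$ in place of $H(t)$ applies to $GOG^\dagger$. The two truncated evolutions have the same endpoint, because $e^{\mathrm{ad}_{\Omega(1)}}=\mathcal U_1(T,0)$. So the error in (4) is at most $Cnz^{-n}\|O\|$. Substituting $n$ and $z$ completes the proof of Proposition 3. ∎

## S4. Models that attain the bounds

### Construction

Take a tree with $N$ vertices, degree at most 4, root $o$ and cost $S$. Let $p(v)$ be the parent of $v$. Put a spin-1/2 on each vertex, with $\hat n_v=|1\rangle\langle1|_v$. We use a quantum East model [18] on the tree,

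$$h=\sum_v\hat n_v+\sum_{v\ne o}\xi_v\,\hat n_{p(v)}\sigma^x_v,\qquad\xi_v=\xi f(|v-p(v)|),$$

where $0<\xi\le\xi_0$ and $\xi_0$ is a small absolute constant.

Let $E$ be the largest eigenvalue of $h$, and set $u=\omega/E$. With $\sigma^+=|1\rangle\langle0|$, drive only the root:

$$H(t)=u\left[h+\Delta\hat n_o+g\,(e^{-i\omega t}\sigma_o^++e^{i\omega t}\sigma_o^-)\right].\tag{11}$$

**Lemma 6.** *Let $N$ be large and $\Lambda=S+N\ln(8/\xi)$. There are real $\Delta,g$ with $|\Delta|,|g|\le\xi$ such that the all-zero state $|0\rangle$ gains energy at least $3\omega/4$ at a stroboscopic time $t\le C\Lambda e^\Lambda/(u\xi)$.*

*Proof.* **Step 1: two isolated levels.** The operator $h$ commutes with $\hat n_o$ and satisfies

$$(1-4\xi)\sum_v\hat n_v\le h\le(1+4\xi)\sum_v\hat n_v.$$

Thus $|0\rangle$ is its ground state, with energy 0 and gap at least $1/2$. The all-one state has mean energy $N$, so $N\le E\le3N/2$.

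For the top of the spectrum we use the gap theorem of Yarotsky, in the form given by Bravyi, DiVincenzo and Loss [19, Theorem 1]. Take independent qubits with unit gaps, and add two-qubit terms of norm at most $2^{-17}/k$ on a graph of degree at most $k$. Then the ground state is unique and the gap is at least $1/2$. Applied to $N-h$, this shows that $E$ is simple and has a gap of at least $1/2$. Call its normalized eigenvector $\psi$.

**Step 2: the matrix element.** Label basis states by their sets $y$ of occupied vertices. The entries of $h$ are nonnegative, so we may take $\psi\ge0$. Explicitly,

$$(h\chi)(y)=|y|\chi(y)+\sum_{v:\,p(v)\in y}\xi_v\,\chi(y\triangle\{v\}).$$

This map preserves the functions that are nonnegative and increasing under inclusion. Indeed, pass from $y$ to $y'=y\cup\{w\}$. The diagonal term increases by at least $\chi(y')$. The term $v=w$ decreases by at most $\xi\chi(y')$, and no other term decreases.

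Power iteration from the constant function now shows that $\psi$ is increasing. Its all-one amplitude is therefore at least $2^{-N/2}$. Since $E$ is simple, this also gives $\hat n_o\psi=\psi$.

In $\psi=E^{-(N-1)}h^{N-1}\psi$, keep only the paths that grow the whole tree from its root. There are $N!/\prod_vs_v$ of them, so

$$M:=\langle\psi|\sigma_o^x|0\rangle\ge2^{-N/2}\frac{N!}{E^{N-1}}\,\xi^{N-1}e^{-S}\ge e^{-\Lambda}.\tag{12}$$

**Step 3: reduction to two levels.** In the frame rotating with $e^{-i\omega t\hat n_o}$, the Hamiltonian (11) is exactly $u\mathcal K$, where

$$\mathcal K=h-E\hat n_o+\Delta\hat n_o+g\sigma_o^x.$$

The two frames coincide at stroboscopic times. At $\Delta=g=0$, the kernel of $\mathcal K$ is spanned by $|0\rangle$ and $\psi$. All other eigenvalues have modulus at least $1/2$. Let $P_0$ project onto this kernel.

For complex $\Delta,g$ in a small polydisc of absolute radius, let $P$ be the Riesz projection of $\mathcal K$ for the circle of radius $1/4$. Kato's transformation [20] is

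$$Q=[PP_0+(1-P)(1-P_0)]\,[1-(P-P_0)^2]^{-1/2}.$$

It is analytic, obeys $QP_0=PQ$ and $\|Q-1\|\le C(|\Delta|+|g|)$, and is real orthogonal for real parameters.

The $2\times2$ matrix $\mathsf k=P_0Q^{-1}\mathcal KQP_0$ is analytic. It is bounded by an absolute constant, because $\mathcal KP$ is a resolvent integral over that circle. Cauchy's estimates give, uniformly in $N$,

$$\mathsf k=\begin{pmatrix}0&gM\\ gM&\Delta\end{pmatrix}+O\big((|\Delta|+|g|)^2\big).$$

For each $|g|\le\xi$, Rouché's theorem gives a unique $\Delta(g)$ with $|\Delta(g)|<\xi$ at which the diagonal entries agree. This function is analytic, is real for real $g$, and vanishes at $g=0$. The off-diagonal entry $\Gamma(g)=\mathsf k_{12}(\Delta(g),g)$ is then analytic, with $|\Gamma|\le1$ and $\Gamma'(0)=M$.

**Step 4: higher orders cannot cancel the coupling for every $g$.** Let $\Gamma_q$ be the Taylor polynomial of $\Gamma$ of degree $q=\lceil2\Lambda/\ln2\rceil$. On $[-\xi/2,\xi/2]$ it differs from $\Gamma$ by at most $2^{-q}\le e^{-2\Lambda}$. Bernstein's inequality on this interval gives

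$$M=|\Gamma_q'(0)|\le\frac{2q}\xi\max|\Gamma_q|.$$

By (12), some real $g$ in the interval satisfies

$$|\Gamma(g)|\ge\frac{\xi e^{-\Lambda}}{2q}-e^{-2\Lambda}\ge\frac{\xi e^{-\Lambda}}{4q}.$$

Fix this $g$ and $\Delta=\Delta(g)$. Then $u\mathcal K$ takes $Q|0\rangle$ to $Q\psi$, up to a phase, in time $\pi/(2u|\Gamma|)$. Rounding this time to a multiple of $T$ changes the rotation angle by at most $uT=2\pi/E$.

So $|0\rangle$ evolves to within $C\xi+C/N$ of $\psi$, up to a phase. We have $\bar H=u(h+\Delta\hat n_o)$, $h\ge0$ and $uE=\omega$. The energy therefore rises from 0 to at least $3\omega/4$. ∎

The infinite-temperature energy of this block is $u(N+\Delta)/2<3\omega/4$. The block thus also meets the halfway criterion of Ref. [1].

### Upper bound in Theorem 1

Take $\xi=\xi_0$ and a tree from Lemma 5 with $2\omega\le N\le8\omega$. Then $1/12\le u\le1/2$, so (11) satisfies (1). Tile an arbitrarily large box with identical uncoupled copies.

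By Lemma 6, the energy density increases by at least $3\omega/(4N)>1/12$. Since $\Lambda\le C\omega F(\omega)$, this happens within time $e^{C\omega F(\omega)}$. ∎

### Upper bound in Theorem 2

Take a path rooted at its left end, with $f(1)=1$, so that $S=\ln N!$. Choose

$$\xi=1/\ln\omega,\qquad N=\lceil(1+4\xi)\omega/W\rceil.$$

Place copies side by side after one idle site. Assign each on-site term to the bond on its left, and subtract the constant $u/2$ from each bond. Then

$$\|h_b(t)\|\le u(1/2+2\xi)\le W/2,$$

so the chain belongs to $\mathcal N(W,K)$.

By Lemma 6, its energy density increases by at least $3\omega/[4(N+1)]\ge W/2$. The time required satisfies

$$\ln t\le\ln N!+N\ln(8\ln\omega)+O(\ln\omega)=\frac\omega W\left[\ln\omega+\ln\ln\omega+O(1)\right].$$

This completes the proof. ∎
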